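# The flip chain on connected regular graphs relaxes in near-linear time

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\Omega$ be the set of connected simple $d$-regular graphs on $V=[n]$, where $dn$ is even, and let $\pi$ be uniform on $\Omega$. Suppose $a,b,c,z$ are distinct, $ab,cz$ are edges and $ac,bz$ are not. Replacing $ab,cz$ by $ac,bz$ is a *switch*. It is a *flip* if $bc$ (or, symmetrically, $az$) is also an edge, called the *hub*. Flips are local and preserve connectivity. Mahlmann and Schindelhauer [MS] proposed random flips as a way to keep a peer-to-peer network random, and the rate of convergence has been open since.

The chain has two standard versions.

* The *walk version* [CDGH] chooses a uniform walk $a,b,c,z$ and performs the flip if it is legal.
* The *exchange version* [ABLMO, Gi] chooses a uniform ordered edge $(b,c)$ and a uniform $a\in N(b)$. If $a\notin N[c]$, it chooses a uniform $z\in N(c)\setminus N[b]$ and flips.

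Here $N[v]=N(v)\cup\{v\}$. Write $G\sim G'$ if $G$ and $G'$ differ by a flip. In both versions the transition matrix $P$ is symmetric, each edge is the hub with probability at most $2/(nd)$, and
$$P(G,G)\ge 1/d,\qquad P(G,G')\ge 1/(nd^3)\quad\text{if }G\sim G'. \tag{1}$$

Let $t_{\rm rel}$ be the inverse spectral gap and $t_{\rm mix}(\varepsilon)$ the total variation mixing time. Let $t_\infty(\varepsilon)$ be the uniform mixing time, the least $t$ with $|P^t(G,G')/\pi(G')-1|\le\varepsilon$ for all $G,G'$.

### Previous results

Feder, Guetz, Mihail and Saberi [FGMS] proved polynomial mixing. The best bound I know of is due to Cooper, Dyer, Greenhill and Handley [CDGH]: for even $d$,
$$t_{\rm rel}=O(d^{35}n^{15}),\qquad t_{\rm mix}(1/4)=O(d^{36}n^{16}\log n).$$
They note that simulations suggest flips are as fast as switches.

For fixed $d$, the switch chain is now known to have relaxation time $\Theta(n)$. This is due to Robertson [Ro], following Tikhomirov and Youssef [TY] in the bipartite case. However, the comparison of flips with switches in [CDGH] loses a factor $d^{12}n^7$.

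More is known about the weaker goal of reaching some expander. Allen-Zhu, Bhaskara, Lattanzi, Mirrokni and Orecchia [ABLMO] showed that $O(n^2d^2\sqrt{\log n})$ steps suffice when $d=\Omega(\log n)$. Giakkoupis [Gi] obtained $O(nd\log^2n)$ when $d=\Omega(\log^2n)$. These results do not control the distribution of the graph and do not cover constant degree.

### New results

Put $\Lambda=d\log n$. There are absolute constants $C,\delta>0$ such that the following hold for all large $n$ and all $3\le d\le n^\delta$.

**Theorem 1.** For both versions, $n/8\le t_{\rm rel}\le n\Lambda^C$.

**Theorem 2.** For both versions,
$$t_{\rm mix}(\varepsilon)\le t_\infty(\varepsilon)\le n\Lambda^C\bigl(n+\log(1/\varepsilon)\bigr),\qquad t_\infty(1/4)\ge dn^2/C.$$

**Theorem 3.** For the exchange version with $d\ge C\log^2n$, we have $n/C\le t_{\rm mix}(1/4)\le n\Lambda^C$.

So for every fixed $d\ge3$, odd or even, the relaxation time is $n$ and the uniform mixing time is $n^2$, up to logarithmic factors. In particular, $n^2\operatorname{polylog}n$ flips turn any connected constant-degree regular graph into a nearly uniform one, which is an expander with high probability. For polylogarithmic $d\ge C\log^2n$, the total variation mixing time is $n$ up to logarithmic factors.

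I do not determine the total variation mixing time for fixed $d$; its exponent remains between 1 and 2. I have not optimised $C$.

### Method

Greenhill, Holt and Wormald [GHW] study a random regular graph after vertex deletions. They use the conditional uniformity of what remains, suppress vertices of degree two, and find an expander with a small amount of attached debris.

We use this picture dynamically. Split two edges off a vertex and suppress the resulting vertex of degree two. Given the remaining graph, the position of the suppressed vertex is uniform, and flips move it by a random walk. If the remaining graph is an expander plus debris, this walk is fast (Section 3), and two such walks simulate a switch (Section 6).

As in [GHW], long thin pieces are the obstruction. A spectral gap sees every graph, so it is not enough that they are rare. Section 4 shows that the same sliding move destroys them quickly.

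## 2. Conventions and expanding cores

Implicit constants are absolute. We choose $\delta$ last, so that each of the finitely many quantities written $\Lambda^{O(1)}$ is at most $n^{1/20}$. Balls are written $B_r(v)$ or $B^G_r(v)$, and have size at most $d^{r+1}$. For $f:\Omega\to\mathbb R$ put
$$\|f\|^2=\pi(f^2),\qquad \mathcal D(f)=\sum_G\pi(G)\sum_{G'\sim G}(f(G)-f(G'))^2.$$
For $h\ge0$ put $\operatorname{Ent}h=\pi(h\log h)-\pi(h)\log\pi(h)$. By (1), the upper bound in Theorem 1 follows from
$$\operatorname{Var}_\pi f\le\Lambda^{O(1)}\mathcal D(f). \tag{2}$$

In the *pairing model*, each vertex has $d$ points and the $dn$ points are matched uniformly. Conditioned on lying in $\Omega$, the resulting graph has law $\pi$. This event has probability at least $e^{-d^2}$, because the graph is simple with probability $\exp((1-d^2)/4+o(1))$ [Mc] and is then connected with probability $1-o(1)$ [CFR].

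Put $\beta=1/(100d)$. Call $G$ *$s$-expanding* if $e(S,V\setminus S)>\beta|S|$ whenever $s\le|S|\le2n/3$.

**Lemma 4.** $\pi(G\text{ is not }s\text{-expanding})\le7e^{d^2-s/6}$.

*Proof.* A given set of $i$ points, with $i$ even, is matched within itself with probability $\binom{dn/2}{i/2}/\binom{dn}{i}\le\binom{dn}{i}^{-1/2}$. For $k\le2n/3$ and $j\le\beta k$,
$$\binom{dn}{dk-j}\ge\binom nk^{d-1}\binom n{k-j}\ge\binom nk^2(3/2)^{(1-\beta)k}.$$
So the expected number of $k$-sets with at most $\beta k$ outgoing pairs is at most
$$(3/2)^{-(1-\beta)k/2}\sum_{j\le\beta k}\binom{dk}j\le e^{-0.2k}(ed/\beta)^{\beta k}\le e^{-k/6}.$$
Sum over $k\ge s$ and condition on $\Omega$. ∎

Put $\gamma=\beta^2/(8d)$.

**Lemma 5.** Let $G$ be $s$-expanding, with $s\ge400d^3$, and let $Z\subset V$ have size at most $2d$. There is a nonempty *core* $W\subseteq V\setminus Z$ with $|V\setminus W|\le6s$ such that every $\psi:W\to\mathbb R$ with mean $\bar\psi$ satisfies
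$$\gamma\sum_{w\in W}(\psi(w)-\bar\psi)^2\le\sum_{ww'\in E(G[W])}(\psi(w)-\psi(w'))^2.$$

*Proof.* If $s>n/6$, take a single vertex. Otherwise let $U\subseteq V\setminus Z$ be a largest set with $|U|\le2n/3$ and $e(U,V\setminus(U\cup Z))\le\beta|U|/2$. Since $d|Z|\le\beta s/2$, expansion forces $|U|<s$.

Put $W=V\setminus(U\cup Z)$. Every nonempty $S\subset W$ with $|S|\le|W|/2$ has $e(S,W\setminus S)>\beta|S|/2$, since otherwise $U\cup S$ contradicts maximality. Cheeger's inequality finishes the proof. ∎

## 3. Sliding a vertex

A *frame* is a simple graph $H$ on $V$ in which one vertex $v$ has degree $d-2$ and all others have degree $d$. A *slot* is an edge of $H$ with neither end in $N_H[v]$. For a slot $e=xy$, let $H+e$ be the simple $d$-regular graph obtained by replacing $xy$ by $xv,vy$.

Conversely, if $x,y$ are nonadjacent neighbours of $v$ in a $d$-regular graph $G$, then $H=G-xv-vy+xy$ is a frame with $H+xy=G$. Each pair $(G,v)$ arises from at most $d^2$ pairs $(H,e)$.

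If $xy$ and $yz$ are distinct slots, then $H+xy$ and $H+yz$ differ by the flip on the path $x,v,y,z$. Let $\Gamma_H$ be the graph on the slots $e$ with $H+e\in\Omega$, two slots being adjacent if they share an end. Since flips preserve connectivity, any slot sharing an end with a slot of $\Gamma_H$ is itself in $\Gamma_H$. Put
$$\mathcal D_H=\sum_{\{e,e'\}\in E(\Gamma_H)}(f(H+e)-f(H+e'))^2.$$
A pair $G\sim G'$ arises in at most four ways, one for each choice of $v$ on the 4-cycle $G\triangle G'$. Hence
$$\sum_H\mathcal D_H\le2|\Omega|\,\mathcal D(f). \tag{3}$$
By Cauchy–Schwarz,
$$(f(H+e)-f(H+e'))^2\le\ell\,\mathcal D_H\quad\text{if }\operatorname{dist}_{\Gamma_H}(e,e')\le\ell. \tag{4}$$

**Lemma 6.** Let $s\ge400d^3$ and $\ell\ge1$. Suppose $H-Z=G-Z$ for some $s$-expanding $G\in\Omega$ and some $Z\supseteq N_H[v]$ with $|Z|\le2d$. Then
$$\sum_{e,e':\ \operatorname{dist}_{\Gamma_H}(e,e')\le\ell}(f(H+e)-f(H+e'))^2\le d^{O(1)}\,ns\ell\,\mathcal D_H.$$

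*Proof.* Take $W$ from Lemma 5. At most $6sd$ edges of $H$ lie outside $G[W]$. By (4), pairs involving one of them contribute at most $6sd^2n\ell\,\mathcal D_H$.

The edges of the connected graph $G[W]$ are slots, and either all or none of them lie in $\Gamma_H$. We may assume that all do and that $|W|\ge2$. Put $\varphi(e)=f(H+e)$. For $w\in W$, choose an edge $e_w\ni w$ of $G[W]$ and put $\psi(w)=\varphi(e_w)$. With all sums taken in $G[W]$,
$$\sum_w\sum_{e\ni w}(\varphi(e)-\psi(w))^2\le\mathcal D_H,\qquad\text{so}\qquad\sum_{ww'}(\psi(w)-\psi(w'))^2\le2\mathcal D_H.$$
Lemma 5 now gives $\sum_e(\varphi(e)-\bar\psi)^2\le(2+4d/\gamma)\mathcal D_H$. Pairs of edges in $G[W]$ contribute at most $dn$ times this. ∎

## 4. Large diameter and short cycles cost energy

Let $X_r(G)$ be the number of vertices $v$ such that $B_r(v)$ does not induce a tree.

**Proposition 7.** There is an absolute constant $\kappa$ such that, for all $f$ and all $r\ge1$,
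$$\pi(\operatorname{diam}\cdot f^2)\le\Lambda^\kappa(\mathcal D(f)+\|f\|^2),\qquad\pi(X_rf^2)\le d^{3r+3}\Lambda^\kappa(\mathcal D(f)+\|f\|^2).$$

*Proof.* Let $U_g$ be the set of vertices on cycles of length at most $g$. Define
$$Y_g(G)=\sum_{v\in U_g}\frac1{|B_g(v)|},\qquad J_\rho(G)=\sum_{v\in V}\frac1{|B_\rho(v)|}.$$

**Step 1.** We show that, for $g\ge3$, $\rho\ge2d+2$ and $R=\rho\lceil\log_2n\rceil$,
$$\pi(Y_gf^2)\le4dR\,\mathcal D(f)+8d^4\,\pi(J_\rho f^2). \tag{5}$$

Fix $G$ and $v\in U_g$. Some $t\in\{\rho,2\rho,\dots,R\}$ satisfies $|B_{t+\rho}(v)|\le2|B_t(v)|$. Since $G$ is connected, at least half of $B_t(v)$ lies outside $N[v]$. Fix a geodesic from $v$ to each such vertex. For some $y\in N(v)$, the set $T$ of these vertices whose geodesic begins with $vy$ has
$$|T|\ge|B_{t+\rho}(v)|/(4d).$$

We choose $x\in N(v)\setminus N[y]$ so that, in the frame $H=G-xv-vy+xy$, the vertex $v$ is within distance $g$ of $\{x,y\}$. The set $N(v)\setminus N[y]$ is nonempty, because $G$ is regular and $y$ has a neighbour outside $N[v]$.

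* If $v$ and $y$ have a common neighbour, any $x$ in this set works.
* Otherwise every $x\in N(v)\setminus\{y\}$ is allowed. Take a cycle through $v$ of length at most $g$. As $d\ge3$, we can choose $x$ so that exactly one of $vx,vy$ lies on this cycle. The rest of the cycle is the required path.

For $u\in T$, let $e_u$ be the last edge of its geodesic. All edges of that geodesic after $vy$ are slots, so $\operatorname{dist}_{\Gamma_H}(xy,e_u)\le R$. The edges $e_u$ are distinct. Every edge of $H+e_u$ that is not in $G$ has both ends in $B^G_t(v)$, so
$$|B_\rho^{H+e_u}(v)|\le|B^G_{t+\rho}(v)|\le4d|T|.$$
By (4), $f(G)^2\le2R\,\mathcal D_H+2f(H+e_u)^2$. Averaging over $u\in T$ gives
$$f(G)^2\le2R\,\mathcal D_H+8d\sum_{e\in\Gamma_H}\frac{f(H+e)^2}{|B_\rho^{H+e}(v)|}. \tag{6}$$

The right side depends only on $H$. A given frame is chosen for at most $d|B_g^H(v)|$ graphs $G$, because $xy$ meets $B_g^H(v)$. Each of these graphs has $B_g^G(v)\supseteq B_g^H(v)$, because $x$ and $y$ are neighbours of $v$ in $G$. So the weights $1/|B^G_g(v)|$ assigned to one frame sum to at most $d$. Multiply (6) by this weight, sum over $(G,v)$ and use (3). This proves (5).

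**Step 2.** Put $g_0=\lceil25\log n\rceil$ and $q=\lceil300\log^2n\rceil$. Let $M(G)$ be the largest size of a set of vertices with pairwise distances greater than $2q$. We show that
$$Y_{g_0}\ge M/12. \tag{7}$$

First, a graph on $k\le n$ vertices with no cycle of length at most $g_0$ has at most $1.1k$ edges. Indeed, around any vertex some $j\le11\log n$ has $|B_{j+1}|\le1.1|B_j|$. The ball $B_{j+1}$ induces a tree, so deleting $B_j$ removes at most $1.1|B_j|$ edges. Now repeat.

Let $w$ be any vertex of $G$. Some multiple $j$ of $g_0+1$, with $j+g_0+1\le q$, satisfies $|B_{j+g_0+1}(w)|\le1.1k$, where $k=|B_j(w)|$. The ball $B_{j+1}(w)$ spans at least $dk/2$ edges, and at most $1.21k$ of them avoid $U_{g_0}$. It therefore contains at least $(1/2-1.21/3)k$ vertices $v\in U_{g_0}$. Each has $|B_{g_0}(v)|\le1.1k$. So $B_q(w)$ contributes at least $1/12$ to $Y_{g_0}$. Summing over $M$ disjoint balls proves (7).

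**Step 3.** Put $k=192d^4$ and $\rho=12kq$. We show that
$$J_\rho\le1+M/k. \tag{8}$$

Take a maximal set $I$ with pairwise distances greater than $\rho/2$. The balls $B_{\rho/2}(w)$, $w\in I$, cover $V$, and each contributes at most 1 to $J_\rho$. So $J_\rho\le|I|$.

If $|I|\ge2$, a geodesic of length greater than $\rho/2$ starts at each $w\in I$. Take its vertices at distances $0,3q,\dots,3(k-1)q$ from $w$. These $k|I|$ vertices have pairwise distances greater than $2q$, which proves (8).

**Conclusion.** Substitute (7) and (8) in (5) with $g=g_0$. Since $8d^4/k=1/24$, we get
$$\pi(Mf^2)\le96dR\,\mathcal D(f)+192d^4\|f\|^2.$$
As $\operatorname{diam}\le(2q+1)M$, the first claim follows.

Using (5) and (8) again gives $\pi(Y_gf^2)\le\Lambda^{O(1)}(\mathcal D(f)+\|f\|^2)$, uniformly in $g$. A ball of radius $r$ that does not induce a tree contains a cycle of length at most $2r+1$. Hence $X_r\le d^{r+1}|U_{2r+1}|\le d^{3r+3}Y_{2r+1}$, which gives the second claim. ∎

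## 5. Two inequalities for switches

Extend $f:\Omega\to[0,\infty)$ by zero to disconnected graphs. Put
$$\mathcal S(f)=\frac1n\sum_{G\in\Omega}\pi(G)\sum_{G'}(f(G)-f(G'))_+^2,$$
where $G'$ ranges over all graphs obtained from $G$ by a switch.

**Lemma 8.** Let $f\ge0$.

(a) $\operatorname{Ent}f^2\le O(\log n)\,(\mathcal S(f)+d^2\|f\|^2)$.

(b) If $\pi(f>0)\le1/2$, then $\|f\|^2\le3\mathcal S(f)$.

Up to the constant, (b) follows from the spectral gap in [Ro]. We include a short proof by the Bochner method and reduction to triples [BCDP, Ca, FQW].

*Proof.* Transpositions $\tau$ of the $dn$ points act on pairings $\Pi$. If $\Pi$ and $\tau\Pi$ are both simple, their graphs are equal or differ by a switch. For simple $\Pi$, each switch comes from two transpositions, and $O(nd^3)$ transpositions destroy simplicity. Let $F(\Pi)$ be the value of $f$ on the graph of $\Pi$, or zero if that graph is not in $\Omega$.

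(a) The log-Sobolev inequality for random transpositions [LY], projected to pairings, gives
$$\operatorname{Ent}F^2\le O\Bigl(\frac{\log(dn)}{dn}\Bigr)\sum_\tau\mathbb E(F(\tau\Pi)-F(\Pi))^2,$$
with entropy and expectation taken in the pairing model. Let $p$ be the probability of $\Omega$ in that model. The left side is at least $p\operatorname{Ent}f^2$. By symmetry the sum equals $2\sum_\tau\mathbb E(F(\Pi)-F(\tau\Pi))_+^2$, which is at most $p\,(4n\mathcal S(f)+O(nd^3)\|f\|^2)$.

(b) Now use the uniform measure on simple pairings. Put $\nabla_\tau F(\Pi)=F(\tau\Pi)-F(\Pi)$ if $\tau\Pi$ is simple, and zero otherwise. Let $\mathcal L=\sum_\tau\nabla_\tau$ and $Q=\sum_\tau\|\nabla_\tau F\|^2=-2\langle F,\mathcal LF\rangle$. For a triple $T$ of points let $\mathcal L_T=\sum_{\tau\subset T}\nabla_\tau$. For any function $F$, expanding the square gives
$$\|\mathcal LF\|^2=\sum_T\|\mathcal L_TF\|^2-(dn-3)Q+\sum_{\sigma,\tau\text{ disjoint}}\langle\nabla_\sigma F,\nabla_\tau F\rangle.$$

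Fix $\Pi$ and $\tau=(ij)$ with $\nabla_\tau F(\Pi)\neq0$. Call a point *near* if its vertex is within distance 3 of the vertex of $i$ or $j$. There are $O(d^4)$ near points. If $k$ is not near, both ends of its edge are at distance at least 2 from the edges changed by $\tau$. This has two consequences for such $k$.

* Every permutation of $i,j,k$ leaves $\Pi$ simple.
* If $\sigma$ moves $k$, is disjoint from $\tau$, and $\sigma\Pi$ is simple, then $\sigma\tau\Pi$ is simple.

On an orbit of the permutations of $T$ that consists of simple pairings, $-\mathcal L_T$ has spectrum in $\{0,3,6\}$. So the first sum is at least $\frac32(dn-O(d^4))Q$.

On an orbit of $\langle\sigma,\tau\rangle$ that consists of simple pairings, $-\nabla_\sigma$ and $-\nabla_\tau$ commute and are positive semidefinite. Such orbits contribute nonnegatively to the last sum. In every other nonzero term, both points of $\sigma$ are near with respect to $\tau$, and vice versa. By $2|xy|\le x^2+y^2$, these terms total at least $-O(d^8)Q$.

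Thus $\|\mathcal LF\|^2\ge dnQ/4$ for all $F$, so every nonzero eigenvalue of $-\mathcal L$ is at least $dn/2$. Switches connect all simple $d$-regular graphs (Havel–Hakimi), and transpositions within vertices connect all pairings of one graph. Hence $\operatorname{Var}F\le Q/(dn)$.

Our $F$ has support of measure at most $1/2$, so $\operatorname{Var}F\ge\mathbb EF^2/2$. If $p'$ is the proportion of simple graphs that are connected, then $\mathbb EF^2=p'\|f\|^2$ and $Q\le4np'\mathcal S(f)$. This proves (b). ∎

## 6. Simulating a switch by two slides

Put $t_0=\lceil(2d/\gamma)\log n\rceil=\Lambda^{O(1)}$. Given integers $s\ge400d^3$ and $\Delta,K\ge1$, let $r$ be the least integer with
$$(d-1)^{r-1}\ge30d(K+t_0+1).$$
Put $\ell_0=r+\Delta+t_0$, $\ell=2\ell_0+1$ and $X=X_{r+2}$. Since $d\le(d-1)^2$, we have $d^r\le(\Lambda K)^{O(1)}$.

Define $\xi(G)=n$ if $G$ is not $s$-expanding. Otherwise define
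$$\xi(G)=s\,\mathbf 1\{\Delta<\min(6s,\operatorname{diam}G)\}+\frac{s(\Delta+t_0+1)}K\,\mathbf 1\{K<6s\}+\frac{X(X+\ell)}n.$$

**Proposition 9.** For all $f\ge0$,
$$\mathcal S(f)\le d^{O(1)}s\ell\,\mathcal D(f)+O(d^3)\,\pi(\xi f^2).$$

*Proof.* Any switch out of $G$ may be *discarded* by bounding its term by $f(G)^2$. If $G$ is not $s$-expanding, we discard all of its at most $d^2n^2$ switches. Switches that are flips contribute at most $\mathcal D(f)$ in total. Now fix an $s$-expanding $G$, and take its core $W$ from Lemma 5 with $Z=\emptyset$.

**Routes into the core.** Call a vertex *far* if its distance from $W$ exceeds $\Delta$. There are at most $6s$ far vertices. Since $G$ is connected, there are none unless $\Delta<\min(6s,\operatorname{diam}G)$.

For each vertex $u$ that is not far, define a random route $\omega_u$. It follows a fixed shortest path to $W$, then takes $t_0$ steps of the walk with matrix $I-L_W/(2d)$, where $L_W$ is the Laplacian of $G[W]$. By Lemma 5, its endpoint is within total variation distance $1/10$ of uniform on $W$.

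The *load* of a vertex $w$ is $\sum_u\Pr(w\in\omega_u)$. The walk is doubly stochastic, so starting points in $W$ contribute at most $t_0+1$ to each load. Call $w$ *heavy* if the other starting points contribute more than $K$, and *light* otherwise. There are at most $6s(\Delta+t_0+1)/K$ heavy vertices, and none if $K\ge6s$.

Say that $y\notin Z$ *escapes* $Z$ if at least $3/4$ of the vertices of $W$ can be reached from $y$ within $\ell_0$ steps in $G-Z$. Two vertices that escape $Z$ are joined in $G-Z$ by a path of length at most $2\ell_0$. We use two criteria for escaping.

* **(E1)** If $y$ is not far and $\Pr(\omega_y\text{ meets }Z)\le1/10$, then $y$ escapes $Z$.
* **(E2)** Suppose $Z$ consists of at most $d$ light vertices. If at least $(d-1)^{r-1}/3$ non-far vertices are within distance $r$ of $y$ in $G-Z$, then $y$ escapes $Z$.

For (E1), the endpoints of routes that avoid $Z$ cover at least $8/10$ of $W$. For (E2), the total load on $Z$ is at most $d(K+t_0+1)$. So one of the stated vertices $u$ has $\Pr(\omega_u\text{ meets }Z)\le1/10$. Walk from $y$ to $u$ and argue as for (E1).

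**Usable vertices.** Call $c$ *tree-like* if $B_{r+2}(c)$ induces a tree. Its *branch* through a neighbour $y$ is the set of $(d-1)^{r-1}$ vertices at distance $r$ from $c$ that are reached through $y$.

Call $c$ *spoiled* if it is far, or $N[c]$ contains a heavy vertex, or it is tree-like and more than $1/20$ of one of its branches is far. Each far vertex is at distance exactly $r$ from at most $d(d-1)^{r-1}$ vertices. Hence
$$\#\text{spoiled}\le(20d+1)\,\#\text{far}+(d+1)\,\#\text{heavy}.$$

Consider a switch $ab,cz\to ac,bz$ from $G$ to $G'$ that is not a flip. Then $a,b\notin N[c]$. We keep it if the following three conditions hold, possibly after exchanging $(a,b)$ with $(c,z)$, and discard it otherwise.

1. Neither $a$ nor $c$ is spoiled.
2. The vertex $c$ is tree-like.
3. Either $a$ is tree-like, or $\Pr(\omega_a\text{ meets }N[c])\le1/10$.

For a fixed non-far $a$, we have $\sum_c\Pr(\omega_a\text{ meets }N[c])\le(d+1)\ell$. So the number of discarded switches is at most
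$$d^2\bigl(2n\,\#\text{spoiled}+X^2+20(d+1)\ell X\bigr)=O(d^3n\,\xi(G)).$$

**The two slides.** For a kept switch, choose distinct $x,y\in N(c)\setminus\{z\}$. They are nonadjacent because $c$ is tree-like. Define two frames with special vertex $c$:
$$H_1=G-xc-cy+xy,\qquad H_2=(H_1+ab)-bc-cz+bz.$$
Here $H_1+ab$ is the graph with $c$ inserted in the slot $ab$. The edges $xy,ab$ are slots of $H_1$, the edges $bz,xy$ are slots of $H_2$, and
$$G=H_1+xy,\qquad H_1+ab=H_2+bz,\qquad H_2+xy=G'.$$
We show that both slides have length at most $\ell$.

For the first, put $Z_1=N[c]\setminus\{x\}$, a set of $d$ light vertices. Every edge of $G-Z_1$ is a slot of $H_1$. The vertex $x$ escapes $Z_1$ by (E2), using the branch of $c$ through $x$.

The vertex $a$ also escapes $Z_1$. If $a$ is not tree-like, this is (E1). If $a$ is tree-like, the connected set $N[c]$ either misses $B_r(a)$ or lies in one component of $G[B_{r+2}(a)]-a$. Then (E2) applies to a branch of $a$ in another component. So $G-Z_1$ contains an $x$–$a$ path of length at most $2\ell_0$, and $\operatorname{dist}_{\Gamma_{H_1}}(xy,ab)\le\ell$.

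For the second, put $Z_2=(N[c]\setminus\{x,z\})\cup\{a\}$, again a set of $d$ light vertices. Every edge of $G-Z_2$ is a slot of $H_2$. Since $\operatorname{dist}(a,c)\ge2$, deleting $a$ cuts off at most a fraction $1/(d-1)\le1/2$ of any branch of $c$. At most $1/20$ of the branch is far. So $x$ and $z$ both escape $Z_2$ by (E2), and $\operatorname{dist}_{\Gamma_{H_2}}(bz,xy)\le\ell$.

**Summation.** For every kept switch,
$$(f(G)-f(G'))^2\le2\bigl(f(H_1+xy)-f(H_1+ab)\bigr)^2+2\bigl(f(H_2+bz)-f(H_2+xy)\bigr)^2.$$
A triple $(H,e,e')$ occurs at most $2d$ times in each role. In the first role it determines $G$, $c$ and $\{a,b\}$, and in the second it determines $G'$, $c$ and $\{b,z\}$. In both cases the remaining vertex is a neighbour of $c$.

Both frames satisfy the hypothesis of Lemma 6 with $Z=N[c]\cup\{a,b\}$. That lemma and (3) bound the contribution of all kept switches to $\mathcal S(f)$ by $d^{O(1)}s\ell\,\mathcal D(f)$. ∎

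## 7. Proofs of Theorems 1 and 2

On a set of measure $e^{-m}$, we must allow debris of size about $m$, which costs a factor $m$ in Proposition 9. The log-Sobolev inequality gains this factor back.

**Proposition 10.** Let $u:\Omega\to[0,1]$ have support of measure $p\le1/2$. Then
$$\|u\|^2\le\Lambda^{O(1)}\mathcal D(u)+p/8.$$

*Proof.* Assume $p>0$. Put $m=\log(1/p)$ and $s=\lceil6m+\Lambda^4\rceil$. By Lemma 4, the graphs that are not $s$-expanding have measure at most $n^{-3}p$. They contribute at most $n^{-2}p$ to $\pi(\xi u^2)$. Note also that $\|u\|^2\le p$. We split at a threshold $m_0\ge\Lambda^4$, chosen in Case 1.

**Case 1: $m\ge m_0$.** Then $s\le8m$. Take
$$\Delta=\lceil\Lambda^{\kappa+5}\rceil,\qquad K=\lceil\Lambda^5(\Delta+t_0+1)\rceil.$$
Both $\ell$ and $d^r$ are $\Lambda^{O(1)}$, independently of $m_0$. On $s$-expanding graphs,
$$\xi\le s\cdot\operatorname{diam}/\Delta+s\Lambda^{-5}+(1+\ell)X.$$
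Proposition 7 therefore gives
$$\pi(\xi u^2)\le m\Lambda^{O(1)}\mathcal D(u)+\bigl(16m\Lambda^{-5}+\Lambda^{O(1)}\bigr)p.$$
By Jensen's inequality, $\operatorname{Ent}u^2\ge m\|u\|^2$. Apply Lemma 8(a) and Proposition 9, and divide by $m$:
$$\|u\|^2\le\Lambda^{O(1)}\mathcal D(u)+\Bigl(O(d^3\Lambda^{-5}\log n)+\frac{\Lambda^{\kappa'}}m\Bigr)p.$$
Here $\kappa'\ge3$ is an absolute constant that does not depend on $m_0$. Choose $m_0=\Lambda^{\kappa'+1}$. The coefficient of $p$ is then $o(1)$.

**Case 2: $m<m_0$.** Now $s\le8m_0=\Lambda^{O(1)}$. Take $\Delta=K=6s$. Again $\ell$ and $d^r$ are $\Lambda^{O(1)}$, and now $\xi=X(X+\ell)/n$ on $s$-expanding graphs.

Suppose $X>n^{1/3}$. Choosing disjoint balls greedily, we find $j=\lceil n^{1/4}\rceil$ disjoint cycles of length at most $g=2r+5$. In the pairing model, $i\le gj$ given pairs all appear with probability at most $(2/(dn))^i$. So the expected number of such families of cycles is at most
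$$\frac1{j!}\Bigl(\sum_{k\le g}n^kd^{2k}\bigl(2/(dn)\bigr)^k\Bigr)^j\le\bigl(e(2d)^{g+1}/j\bigr)^j\le e^{-j}.$$
Hence $\pi(X>n^{1/3})\le e^{d^2-j}\le n^{-3}p$. Since $\xi\le2n$ everywhere, it follows that $\pi(\xi u^2)=O(n^{-1/3})p$. Lemma 8(b) and Proposition 9 finish the proof. ∎

**Proof of Theorem 1.** We deduce (2) by Maz'ya's dyadic truncation. Subtract a median from $f$, and let $h$ be its positive or negative part. For $k\in\mathbb Z$ put
$$p_k=\pi(h>2^k)\le1/2,\qquad u_k=\min\{1,(2^{-k}h-1)_+\}.$$
Proposition 10 gives $p_{k+1}\le\Lambda^{O(1)}\mathcal D(u_k)+p_k/8$. Also $\sum_k2^k|u_k(G)-u_k(G')|=|h(G)-h(G')|$, so $\sum_k4^k\mathcal D(u_k)\le\mathcal D(h)$. The finite sum $\Sigma=\sum_k4^kp_k$ therefore satisfies
$$\Sigma/4\le\Lambda^{O(1)}\mathcal D(h)+\Sigma/8.$$
Thus $\|h\|^2\le4\Sigma\le\Lambda^{O(1)}\mathcal D(h)$. Since $\mathcal D(f_+)+\mathcal D(f_-)\le\mathcal D(f)$, inequality (2) follows.

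For the lower bound, use the indicator that $\{1,2\}$ is an edge as a test function. This event has probability $d/(n-1)\le1/2$. A step removes a given edge only if the hub is one of the $2(d-1)$ adjacent edges, which has probability at most $4/n$. So the gap is at most $8/n$. ∎

**Proof of Theorem 2.** By (1), all eigenvalues of $P$ are at least $-1+2/d$. So all nontrivial eigenvalues have modulus at most $1-1/t_{\rm rel}$, and
$$|P^t(G,G')/\pi(G')-1|\le|\Omega|e^{-t/t_{\rm rel}}.$$
Since $|\Omega|\le n^{dn}$, the upper bound follows.

For the lower bound, fix a set $S$ of even size between $n/3$ and $n/2$. Take connected $d$-regular graphs on $S$ and on $V\setminus S$, and switch a cycle edge of one with a cycle edge of the other. The result $G_0$ lies in $A=\{G\in\Omega:e(S,V\setminus S)=2\}$.

A flip changes the size of this cut only if its hub crosses the cut. So $P^t(G_0,A)\ge(1-4/(nd))^t$. On the other hand, a connected graph has at most $(dn)^2$ vertex sets with exactly two outgoing edges. By symmetry, $\pi(A)\le(dn)^2/\binom n{|S|}\le e^{-n/4}$. At $t=t_\infty(1/4)$ we have $P^t(G_0,A)\le\frac54\pi(A)$, which forces $t\ge dn^2/C$. ∎

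## 8. Proof of Theorem 3

The lower bound follows from the standard inequality $t_{\rm mix}(1/4)\ge(t_{\rm rel}-1)\log2$. For the upper bound we use two published facts about the exchange version $(G_t)$. Write $L$ for the Laplacian of the current graph and $0=\mu_1\le\mu_2\le\dots\le\mu_n\le2d$ for its eigenvalues.

* **[Gi].** If $d\ge C\log^2n$, then from any connected start, after $O(nd\log^2n)$ steps the graph has conductance at least an absolute positive constant with probability $1-o(1)$.
* **[ABLMO, Lemmas 3.3 and 3.5].** The one-step change $D$ of $L$ has operator norm at most 2 and satisfies
$$\mathbb ED=\frac4{d^2n}\bigl((d+1)L-L^2\bigr),\qquad\mathbb ED^2\preceq\frac{40}{dn}L.$$

By the first fact and Cheeger's inequality, we may assume $\mu_2(G_0)\ge100\log n$. It suffices to reach total variation distance $1/10$ from such a start in $n\Lambda^{O(1)}$ steps.

**Expansion persists.** Following [ABLMO], put $\Phi=\sum_{i\ge2}e^{-\mu_i/20}$. The second fact, the Golden–Thompson inequality and the bound $e^{-x}\le1-x+x^2$ for $|x|\le1$ give
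$$\mathbb E[\Phi(G_{t+1})\mid G_t]\le\Phi(G_t)-\frac1{5d^2n}\sum_{i\ge2}e^{-\mu_i/20}\mu_i(d/2-\mu_i)\le\Phi(G_t)+e^{-d/40}.$$
So $\mathbb E\Phi(G_t)\le2n^{-3}$ for $t\le n^2$, and $\Pr(\mu_2(G_t)<1)\le1/n$. A graph with $\mu_2\ge1$ has $e(S,V\setminus S)\ge|S|(n-|S|)/n$, so it is $s$-expanding for every $s\ge1$.

**Entropy decays.** Take $s=400d^3$ and $\Delta=K=6s$. Lemma 8(a) and Propositions 7 and 9 give a number $\Theta=\Lambda^{O(1)}$ such that, for all $f\ge0$,
$$\operatorname{Ent}f^2\le\Theta\bigl(\mathcal D(f)+\|f\|^2+n\,\pi(f^2\mathbf 1\{\mu_2<1\})\bigr).$$
Let $h_t$ be the density of the law of $G_t$ with respect to $\pi$. Then $\operatorname{Ent}h_t\le\Theta(\mathcal D(\sqrt{h_t})+2)$ for $t\le n^2$.

Under any probability measure, $\operatorname{Ent}g^2\ge\operatorname{Var}g$ for $g\ge0$. Using (1), we obtain the following form of an inequality of Miclo:
$$\operatorname{Ent}h_t-\operatorname{Ent}h_{t+1}=\sum_G\pi(G)\operatorname{Ent}_{P(G,\cdot)}h_t\ge\sum_G\pi(G)\operatorname{Var}_{P(G,\cdot)}\sqrt{h_t}\ge\frac{\mathcal D(\sqrt{h_t})}{nd^4}.$$
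Thus $(\operatorname{Ent}h_t-2\Theta)_+$ contracts by a factor $1-1/(nd^4\Theta)$ at each step $t\le n^2$. Since $\operatorname{Ent}h_0\le dn\log n$, there is a time $t_1\le n\Lambda^{O(1)}$ with $\operatorname{Ent}h_{t_1}\le2\Theta+1$.

**The spectral gap finishes.** Put $J=100(\Theta+1)$. Since $\pi(h_{t_1}\log_+h_{t_1})\le2\Theta+2$, the law of $G_{t_1}$ gives mass at most $1/50$ to $\{h_{t_1}>e^J\}$. It is therefore within total variation distance $1/50$ of a law with density at most $2e^J$. After $\lceil(J+5)t_{\rm rel}\rceil$ further steps, the latter law is within $1/50$ of $\pi$. By Theorem 1, the total time is $n\Lambda^{O(1)}$. ∎
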